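# Every ergodic nonsingular transformation is orbit equivalent to an Anosov diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that each $C^1$-neighborhood of a volume preserving Anosov diffeomorphism contains, up to orbit equivalence, every ergodic nonsingular transformation of a nonatomic space. Thus all Krieger types and all associated flows occur for $C^1$ Anosov diffeomorphisms. Stable type $III_1$ is generic in the closure of the Anosov diffeomorphisms that preserve some smooth volume.

## 0. Introduction

This paper treats Anosov diffeomorphisms as nonsingular transformations of $(M,m)$, where $M$ is a closed connected Riemannian manifold and $m$ is its normalized volume. A *smooth volume* is a measure $\rho m$ with $\rho$ positive and $C^\infty$. *Conservative* means that there is no wandering set of positive measure.

A conservative Anosov diffeomorphism of class $C^2$ has an invariant probability equivalent to $m$ [GuOs], and so it is ergodic of type $II_1$. Kosloff discovered that this fails in class $C^1$. Starting from nonsingular Markov shifts, he constructed Anosov diffeomorphisms of type $III_1$ on $\mathbb T^2$ [Ko1], and of stable type $III_1$ on $\mathbb T^d$ for $d=2$ and $d\ge4$ [Ko2]. This leads to the following problem.

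> *Which Krieger types, and which orbit equivalence classes, occur among $C^1$ Anosov diffeomorphisms? Do they all occur on one manifold?*

To our knowledge, no example of type $II_\infty$ or of type $III_\lambda$ with $\lambda<1$ was known, and neither was an example of type $III$ on $\mathbb T^3$. We show that there is no restriction on the class.

**Theorem A (main result).** *Let $f$ be a $C^1$ Anosov diffeomorphism of $M$ preserving a smooth volume. Let $S$ be an ergodic invertible nonsingular transformation of a nonatomic standard probability space. Then every $C^1$-neighborhood of $f$ contains an Anosov diffeomorphism $g$ such that $(M,m,g)$ is ergodic and orbit equivalent to $S$.*

In particular, on each torus of dimension at least $2$, every ergodic flow is the associated flow of an Anosov diffeomorphism. For comparison, all Krieger types occur for smooth circle diffeomorphisms [Ka]. Nonsingular Bernoulli shifts are more rigid: on two symbols they are never of type $II_\infty$ [BjKoVa], and on any base their associated flows are infinitely divisible [BeVa].

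Our starting point is the method by which Danilenko, Kosloff and Roy proved that a generic nonsingular Poisson suspension is of type $III_1$ [DaKoRo]. They work in a Polish topology that controls the Radon–Nikodym derivative, where type $III_1$ is a $G_\delta$ condition (cf. [ChHaPr]). To prove density they use a long tower along which the mass changes slowly, and close it up [DaKoRo, Proposition 5.2]. The result is close to a measure preserving transformation, although the total change along the tower may be large.

We carry this over to the $C^1$-topology. Slow changes of the Jacobian along Rokhlin towers were already used by Avila and Bochi to destroy absolutely continuous invariant measures [AvBo]. We need to keep such a measure and prescribe its density. The difficulty is that uniformly close densities need not be related by a diffeomorphism $C^1$-close to the identity (cf. [BuKl]). We therefore let the density oscillate rapidly in one phase, transported by the dynamics, and solve the Jacobian equation by Moser's method [Mo]. The Baire category argument then gives the next theorem.

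**Theorem B.** *Let $\mathcal A$ be the $C^1$-closure, within the Anosov diffeomorphisms of $M$, of the $C^\infty$ ones that preserve some smooth volume. The $g\in\mathcal A$ whose Maharam extension is power weakly mixing form a dense $G_\delta$ in $\mathcal A$. All of them are of stable type $III_1$.*

Theorem A concerns exceptional types, so there we iterate the perturbation and make the successive phases imitate a given Markov chain. A chain with nontrivial tail gives one more phenomenon that cannot occur in class $C^2$.

**Theorem C.** *Every $C^1$-neighborhood of an $f$ as in Theorem A contains a conservative Anosov diffeomorphism with exactly two ergodic components.*

Sections 1 and 2 contain preliminaries on Maharam extensions and on Markov chains. The perturbation is constructed in §3. Theorems A and C are proved in §4, and Theorem B in §5. Appendix A solves the divergence equation needed in §3.

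## 1. Maharam extensions and their invariant functions

We identify the real $L^1$-space of a $\sigma$-finite measure with the space of absolutely continuous finite signed measures, and write $\|\cdot\|$ for total variation. For an invertible nonsingular transformation $Q$ and $\lambda\in L^1$, put
$$
\operatorname{av}^Q_L\lambda:=\frac1L\sum_{j=0}^{L-1}Q^j_*\lambda,\qquad
N_Q(\lambda):=\sup\Big\{\int\psi\,d\lambda\ \Big|\ \psi\circ Q=\psi,\ |\psi|\le1\Big\}.
$$
If a map $\pi$ generates the $Q$-invariant $\sigma$-algebra, then $N_Q(\lambda)=\|\pi_*\lambda\|$. Our use of such seminorms to identify flows is in the spirit of [CoWo].

**Lemma 1.1.** $N_Q(\lambda)=\inf_L\|\operatorname{av}^Q_L\lambda\|=\lim_L\|\operatorname{av}^Q_L\lambda\|$.

*Proof.* Clearly $N_Q(\lambda)\le\|\operatorname{av}^Q_L\lambda\|$. Choose $|\psi_L|\le1$ with $\int\psi_L\,d\operatorname{av}^Q_L\lambda=\|\operatorname{av}^Q_L\lambda\|$. Every weak$^*$ limit point of $\frac1L\sum_{j<L}\psi_L\circ Q^j$ is invariant. Hence $\limsup_L\|\operatorname{av}^Q_L\lambda\|\le N_Q(\lambda)$. $\square$

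Let $T$ be an invertible nonsingular transformation of a probability space $(\Omega,m)$, and put $\omega_T:=\log\frac{dm\circ T}{dm}$. The *Maharam extension* is
$$
\widetilde T(x,t):=(Tx,\ t+\omega_T(x)),
$$
and we equip $\Omega\times\mathbb R$ with $m\times\mathrm{Leb}$. Let $\mathcal I(T)$ be the algebra of bounded $\widetilde T$-invariant functions. The translations in $t$ act on $\mathcal I(T)$, and this action is the *associated flow*. Its fixed elements are the $T$-invariant functions.

We use the Dye–Krieger classification ([Kr], see also [DaSi]). An ergodic transformation of a nonatomic space is of type $III$ exactly when its flow is not the translation flow on $\mathbb R$. Two such transformations are orbit equivalent if and only if both are of type $II_1$, both are of type $II_\infty$, or both are of type $III$ with isomorphic flows. Every ergodic flow is an associated flow.

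Suppose that $T$ preserves $\varrho m$ with $\varrho>0$, so that $\omega_T=\log\varrho-\log\varrho\circ T$. The substitution $t\mapsto t+\log\varrho(x)$ conjugates $\widetilde T$ to $T\times\mathrm{id}$. Therefore, if $\tau$ generates the $T$-invariant $\sigma$-algebra, the $\widetilde T$-invariant one is generated by
$$
(x,t)\mapsto(\tau(x),\ t+\log\varrho(x)).\tag{1-1}
$$
Also, if $\lambda$ has density $\Lambda$, then $\operatorname{av}^{\widetilde T}_L\lambda$ has density
$$
\frac1L\sum_{j<L}\frac{\varrho(x)}{\varrho(T^{-j}x)}\,\Lambda\Big(T^{-j}x,\ t+\log\frac{\varrho(x)}{\varrho(T^{-j}x)}\Big).\tag{1-2}
$$

Now embed $M$ isometrically in a Euclidean space. For $C^1$ maps of $M$, let $d_0$ be the uniform distance and put
$$
d_1(g,g'):=\max\Big\{d_0(g,g'),\ \max_{|\xi|=1}|Dg\,\xi-Dg'\xi|\Big\}.
$$
For a diffeomorphism $\kappa$ put $|\kappa|:=\max\{d_1(\kappa,\mathrm{id}),\max|\omega_\kappa|\}$. Then
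$$
d_1(\kappa g,g)\le|\kappa|\max(1,\|Dg\|),\qquad |\omega_{\kappa g}-\omega_g|\le|\kappa|.\tag{1-3}
$$

**Lemma 1.2.** *Let $\lambda\in L^1(M\times\mathbb R)$ and $\epsilon>0$. There is $\eta>0$ such that $\|\widetilde h_*\lambda-\lambda\|<\epsilon$ for every $h\in\mathrm{Diff}^1(M)$ with $d_0(h,\mathrm{id})\le\eta$ and $|\omega_h|\le\eta$. In particular, $g\mapsto\widetilde g_*\lambda$ is continuous on $\mathrm{Diff}^1(M)$.*

*Proof.* The density of $\widetilde h_*\lambda$ at $\widetilde h(x,t)$ is $e^{-\omega_h(x)}\Lambda(x,t)$. This gives the claim when $\Lambda$ is continuous with compact support. The general case follows because $\widetilde h_*$ is an isometry. $\square$

For an open set $\mathcal U\subset\mathrm{Diff}^1(M)$, let $\mathcal V(\mathcal U)$ be the set of its $C^\infty$ elements that preserve a smooth volume. We call $\mathcal U$ *admissible* if each element of $\mathcal V(\mathcal U)$ is mixing for its invariant volume. The Anosov diffeomorphisms form an open set, and it is admissible [AnSi]. We use no other property of them.

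## 2. Markov chains and their tail relations

Let $A_0$ be a singleton and let $A_1,A_2,\dots$ be finite sets. Let $P_n$ be a stochastic $A_{n-1}\times A_n$ matrix with strictly positive entries. These data define a Markov measure $\nu$ on $Y:=\prod_{n\ge1}A_n$, which we call a *positive chain*. Put
$$
D_n(y):=\prod_{j=1}^n\frac1{|A_j|\,P_j(y_{j-1},y_j)}.
$$
Two points are *tail equivalent* if they agree from some index on. If $y_j=y'_j$ for all $j\ge n$, the Radon–Nikodym cocycle of the tail relation is
$$
\Delta(y,y')=D_n(y)/D_n(y').\tag{2-1}
$$
The Maharam extension of the tail relation identifies $(y,t)$ with $(y',t+\log\Delta(y,y'))$. Let $\mathcal I(\nu)$ be its algebra of bounded invariant functions. For $\lambda\in L^1(Y\times\mathbb R)$ define
$$
\Pi_n(y,t):=(y_n,\ t+\log D_n(y)),\qquad N_\nu(\lambda):=\limsup_{n\to\infty}\|(\Pi_n)_*\lambda\|.
$$
Then $N_\nu$ is a seminorm and $N_\nu\le\|\cdot\|$.

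**Lemma 2.1.** *If $\psi\in L^\infty(Y\times\mathbb R)$ satisfies $|\int\psi\,d\lambda|\le N_\nu(\lambda)$ for all $\lambda$, then $\psi\in\mathcal I(\nu)$.*

*Proof.* The tail relation is generated by the maps $\gamma$ that permute the symbols in one coordinate. By (2-1), $\Pi_n\circ\widetilde\gamma=\Pi_n$ for large $n$. Hence $N_\nu(\widetilde\gamma_*\lambda-\lambda)=0$ for all $\lambda$, and so $\psi\circ\widetilde\gamma=\psi$. $\square$

**Lemma 2.2.** *For every ergodic transformation $S$ of type $III$ there is a positive chain whose tail relation is ergodic and has the same associated flow as $S$.*

*Proof.* By the theorem of Dooley and Hamachi [DoHa], $S$ is orbit equivalent to a Markov odometer. That is, its orbit relation is isomorphic to the tail relation on the path space $Y_0$ of a Bratteli diagram with finite levels, equipped with a Markov measure $\nu^0$ that charges every finite path.

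Let $A_n$ be the set of edges of level $n$. Let $P^0_n(a,a')$ be the probability of passing from $a$ to $a'$, which is $0$ unless $a'$ continues $a$. Let $\eta_n$ be $2^{-n}$ times the least positive entry of $P_n^0$, and put
$$
P_n:=(1-\eta_n)P^0_n+\eta_n/|A_n|.
$$
Along paths we have $|P_n/P^0_n-1|\le2^{-n}$. So the restriction of $\nu$ to $Y_0$ is equivalent to $\nu^0$. By the Borel–Cantelli lemma, $\nu$-a.e. $y$ is a path from some level on, and hence is tail equivalent to a point of $Y_0$. Restricting a relation to a set that meets almost every class changes neither ergodicity nor the associated flow. $\square$

## 3. Approximation of circle extensions by volume preserving diffeomorphisms

Let $\mathbb T=\mathbb R/\mathbb Z$. If $a(x,s)$ is smooth on $M\times\mathbb T$ and has zero mean in $s$, let $Ia$ be its primitive in $s$ with zero mean. Note that $\max|Ia|\le\max|a|$.

A *profile with constant $K\ge1$* is a smooth function $p$ on $M\times\mathbb T$ such that
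$$
\int_{\mathbb T}p(x,s)\,ds=1,\qquad K^{-1}\le p\le K,\qquad|\partial_sp|\le K.
$$
It determines circle diffeomorphisms $\varphi_x(s):=s+I(p-1)(x,s)$, with $\varphi_x'=p(x,\cdot)$. If $f$ preserves $\rho m$, we put
$$
F(x,s):=(fx,\ \varphi_{fx}^{-1}\varphi_x(s)).
$$
The map $(x,s)\mapsto(x,\varphi_x(s))$ conjugates $F$ to $f\times\mathrm{id}$. So $F$ preserves $\rho p\cdot(m\times\mathrm{Leb})$. If $f$ is ergodic, the $F$-invariant $\sigma$-algebra is generated by $\tau(x,s):=\varphi_x(s)$.

The next proposition says that diffeomorphisms of $M$ itself can imitate $F$.

**Proposition 3.1.** *There is $C=C(M)\ge1$ with the following property. Let $f$ be an ergodic $C^\infty$ diffeomorphism preserving a smooth volume $\mu=\rho m$. Let $p$ be a profile with constant $K$ such that*
$$
\delta:=\max|p(fx,s)-p(x,s)|\le K^{-3}.
$$
*Then there are $C^\infty$ diffeomorphisms $\kappa_i$, smooth functions $p_i$ on $M$ and Borel maps $s_i:M\to\mathbb T$ such that, with $g_i:=\kappa_if$ and $\iota_i(x):=(x,s_i(x))$:*

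1. *$g_i$ preserves $p_i\mu$, and $\min p\le p_i\le\max p$;*
2. *$d_0(\kappa_i,\mathrm{id})\to0$ and $\limsup_i|\kappa_i|\le CK^3\delta$;*
3. *$(\iota_i)_*m\to m\times\mathrm{Leb}$ weakly;*
4. *$m\{p_i\ne p\circ\iota_i\}\to0$, and $\operatorname{dist}(\iota_i\circ g_i,F\circ\iota_i)\to0$ in measure.*

*Proof.* Fix $0<\eta<K^{-4}$, an integer $q>1/\eta$, and a smooth function $w$ on $M$ with finitely many critical points. By the Rokhlin lemma and inner regularity, there are $H>2q$ and a compact set $B$ free of critical points such that $B,fB,\dots,f^HB$ are disjoint and
$$
G:=\bigcup_{q\le j<H-q}f^jB\quad\text{satisfies}\quad m(G)>1-\eta.
$$
Choose an open set $U\supset B$, also free of critical points, with $U,fU,\dots,f^HU$ disjoint. Let $V$ be the union of these sets. Redefine $w$ on $V$ by $w(f^jx):=w(x)$ for $x\in U$, and put $v:=\nabla w/|\nabla w|^2$. Then
$$
dw(v)=1,\qquad|dw|\,|v|=1\quad\text{on }V.\tag{3-1}
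$$
The second identity is the reason why the estimates below do not deteriorate with $H$.

Take a smooth $\chi_0:U\to[0,1]$ with compact support, equal to $1$ on $B$. For $x\in U$ put
$$
\chi(f^jx):=\chi_0(x)\min\{1,\ j/q,\ (H-j)/q\},
$$
and put $\chi:=0$ off $V$. Then $\chi$ is smooth, $|\chi\circ f-\chi|\le\eta$, and $\chi=\chi\circ f=1$ on $G$. For $0\le t\le1$ set
$$
\sigma:=\chi\cdot(p-1),\qquad b(x,s):=\sigma(x,s)-\sigma(f^{-1}x,s),\qquad\sigma_t:=\sigma-(1-t)b.
$$
These functions have compact support in $V\times\mathbb T$ and zero mean in $s$. Moreover,
$$
|b|\le\delta+K\eta,\qquad K^{-1}\le1+\sigma_t\le K,\qquad|\partial_s\sigma_t|\le K.\tag{3-2}
$$
For such a function $a$ and $k\in\mathbb N$, write $a^k(x):=a(x,kw(x))$, extended by zero off $V$. Since $w$ is constant along the tower, $\sigma_0^k=\sigma^k\circ f^{-1}$. Hence $\int b^k\,d\mu=0$.

In what follows, $O(\cdot)$ refers to $k\to\infty$ with everything else fixed. Lemma A.1 gives smooth vector fields $X_k$ such that
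$$
\operatorname{div}_\mu X_k=b^k,\qquad X_k=k^{-1}(Ib)^kv+W_k,\qquad\|W_k\|_{C^0}=O(k^{-2}),\quad\|W_k\|_{C^1}=O(k^{-1}).
$$
Let $\varrho_t:=1+\sigma_t^k$ and $Z_t:=-X_k/\varrho_t$. Let $\kappa^t$ be the flow of $Z_t$, and put $g:=\kappa^1f$.

We have $\partial_t\varrho_t+\operatorname{div}_\mu(\varrho_tZ_t)=0$, so $\kappa^1$ sends $\varrho_0\mu$ to $\varrho_1\mu$. Also $f$ sends $\varrho_1\mu$ to $\varrho_0\mu$. Thus $g$ preserves $\varrho_1\mu$.

*Claim 1.* $d_0(\kappa^1,\mathrm{id})=O(k^{-1})$ and $|\kappa^1|\le CK^3(\delta+K\eta)+O(k^{-1})$.

Indeed, $Z_t=O(k^{-1})$. Differentiation gives
$$
\nabla X_k=b^k\,dw\otimes v+O(k^{-1}),\qquad d\varrho_t=k(\partial_s\sigma_t)^k\,dw+O(1).
$$
By (3-1) and (3-2),
$$
|\nabla Z_t|\le K|\nabla X_k|+K^2|X_k|\,|d\varrho_t|\le2K^3(\delta+K\eta)+O(k^{-1}).
$$
The right side is at most $5$ for large $k$. Gronwall's inequality bounds $d_1(\kappa^1,\mathrm{id})$ as claimed, and $|\omega_{\kappa^1}|\le\max_t|\operatorname{div}_mZ_t|$. This proves Claim 1.

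*Claim 2.* Uniformly in $x\in G$, we have $kw(gx)=\varphi_{fx}^{-1}\varphi_x(kw(x))+O(k^{-1})$.

Put $\Phi_t:=kw+(I\sigma_t)^k$ on $V$. Then $\partial_t\Phi_t=(Ib)^k$ and $d\Phi_t=k\varrho_t\,dw+O(1)$. So, on compact subsets of $V$,
$$
\partial_t\Phi_t+d\Phi_t(Z_t)=(Ib)^k-k\,dw(X_k)+O(k^{-1})=O(k^{-1}).
$$
For large $k$, the trajectories starting in $fG$ stay in a fixed compact subset of $V$. Therefore $\Phi_1(gx)=\Phi_0(fx)+O(k^{-1})$ for $x\in G$.

Since $\chi(x)=1$, we have $\Phi_0(fx)=\varphi_x(kw(x))$. Since $\chi(fx)=1$ and $gx$ is within $O(k^{-1})$ of $fx$, we have $\Phi_1(gx)=\varphi_{fx}(kw(gx))+O(k^{-1})$. As $\varphi_{fx}^{-1}$ is $K$-Lipschitz, Claim 2 follows.

Finally, $w$ is a submersion on $V$, so it sends absolutely continuous measures to absolutely continuous measures. By the Riemann–Lebesgue lemma, the image of $m|_V$ under $x\mapsto(x,kw(x)\bmod1)$ tends weakly to $m|_V\times\mathrm{Leb}$.

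Now take $\eta_i\to0$, and for each $i$ take $k$ large enough. Put $\kappa_i:=\kappa^1$ and $p_i:=\varrho_1$. Put $s_i:=kw\bmod1$ on $V$ and $s_i:=0$ elsewhere. Then $p_i=p\circ\iota_i$ on $G$, and (1)–(4) hold. $\square$

The first marginal of $(\iota_i)_*m$ is always $m$. Hence (3) implies
$$
\int u\cdot(u'\circ\iota_i)\,dm\to\iint u(x)\,u'(x,s)\,dm(x)\,ds\tag{3-3}
$$
for every $u\in L^1(m)$ and every bounded, almost everywhere continuous $u'$.

**Corollary 3.2.** *In Proposition 3.1, $\operatorname{dist}(\tau\iota_ig_i^j,\ \tau\iota_i)\to0$ in measure for each $j\in\mathbb Z$. If $\lambda\in L^1(M\times\mathbb R)$ has a continuous density with compact support, then for each $L$*
$$
\|\operatorname{av}_L^{\widetilde g_i}\lambda\|\to\|\operatorname{av}_L^{\widetilde F}(\lambda\times\mathrm{Leb})\|.
$$

*Proof.* The functions $\omega_{g_i}$ are uniformly bounded and $F^{\pm1}$ are uniformly continuous. So (4) can be iterated. For each $j\in\mathbb Z$, both
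$$
\operatorname{dist}(\iota_ig_i^j,\ F^j\iota_i)\qquad\text{and}\qquad(\rho p_i)\circ g_i^j-(\rho p)\circ F^j\circ\iota_i
$$
tend to $0$ in measure. The first assertion follows because $\tau\circ F=\tau$.

For the second, integrate the modulus of (1-2) over $t$. For $g_i$ and for $F$ alike, the result is one and the same continuous function of the $M$-coordinates of $L$ points of the backward orbit and of the values of the invariant density at these points. These arguments range over a fixed compact set. It remains to apply (3). $\square$

## 4. Diffeomorphisms with a prescribed associated flow

The main result of this section is the following.

**Theorem 4.1.** *Let $\mathcal U$ be admissible and $f\in\mathcal V(\mathcal U)$. Let $\nu$ be a positive chain, and let $\epsilon_n>0$ be summable. Then there are $g\in\mathcal U$ and Borel maps $\zeta:M\to Y$ and $\beta:M\to\mathbb R$ such that*
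$$
\zeta_*m\ll\nu,\qquad\|\zeta_*m-\nu\|\le3\sum_n\epsilon_n,
$$
*and the map $\Theta(x,t):=(\zeta(x),\ t+\beta(x))$ satisfies*
$$
\mathcal I(g)=\{\psi\circ\Theta\mid\psi\in\mathcal I(\nu)\}.
$$

*Proof.* We first encode the chain by profiles. Split $\mathbb T$ into $|A_n|$ equal arcs labelled by $A_n$, and let $[s]_n$ be the label of the arc containing $s$. For $a\in A_{n-1}$, the step function $s\mapsto|A_n|P_n(a,[s]_n)$ has mean $1$. Let $r_a$ be its convolution with a narrow smooth probability density.

Let $\varphi_a$ be the circle diffeomorphism with $(\varphi_a^{-1})'=r_a$, normalized by a rotation of its argument so that $\varphi_a-\mathrm{id}$ has zero mean. Put $p_a:=\varphi_a'=1/(r_a\circ\varphi_a)$. Then $\varphi_a=\mathrm{id}+I(p_a-1)$ and $p_a\le1/\min P_n$. The image of Lebesgue measure under $\varphi_a$ has density $r_a$.

If the smoothing is narrow enough, then
$$
p_a(s)=\frac1{|A_n|P_n(a,[\varphi_a(s)]_n)}\tag{4-1}
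$$
off a finite union of arcs of total length less than $\epsilon_n$, and
$$
\sum_{a'\in A_n}\big|\mathrm{Leb}\{s\mid[\varphi_a(s)]_n=a'\}-P_n(a,a')\big|<\epsilon_n.\tag{4-2}
$$
Let $K_n$ be a common constant for the profiles $p_a$, $a\in A_{n-1}$. All these objects are fixed in advance.

Fix a dense sequence $(\lambda_j)$ in $L^1(M\times\mathbb R)$ with continuous compactly supported densities. By (1-3), there is $\delta_1\in(0,1)$ with the following property. Whenever $|\kappa_n|\le2^{1-n}\delta_1$ for all $n$, the maps $\kappa_n\cdots\kappa_1f$ belong to $\mathcal U$ and converge in $C^1$ to an element of $\mathcal U$.

We construct inductively $g_n\in\mathcal V(\mathcal U)$, an invariant smooth volume $\rho_nm$ for $g_n$, Borel maps $\zeta_n:M\to A_n$, positive numbers $\gamma_n,\delta_{n+1}$ and integers $\ell_{n+1}\ge2$. They will satisfy $\int\rho_n\,dm>\frac12$, $CK_{n+1}^4<\delta_{n+1}\ell_{n+1}$, and
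$$
m\{x\mid\zeta_n(g_n^jx)\ne\zeta_n(x)\text{ for some }0<j<\ell_{n+1}\}<\epsilon_{n+1}.\tag{4-3}
$$
We write $\pi_n(x,t):=(\zeta_n(x),\ t+\log\rho_n(x))$.

To start, let $g_0:=f$, let $\rho_0$ be its invariant probability density, let $\zeta_0$ be constant, let $\gamma_0:=1$, and take $\ell_1$ large. Step $n$ consists of five choices, whose order matters.

*(a) The profile.* Take a smooth map $\theta^0$ from $M$ to the simplex of probability vectors on $A_{n-1}$ that equals the point mass at $\zeta_{n-1}(x)$ off a set of very small measure. Put
$$
\theta:=\frac1{\ell_n}\sum_{j<\ell_n}\theta^0\circ g_{n-1}^j,\qquad p(x,s):=\sum_{a\in A_{n-1}}\theta_a(x)\,p_a(s).
$$
By (4-3) for $n-1$, we can choose $\theta^0$ so that $p(x,\cdot)=p_{\zeta_{n-1}(x)}$ off a set $E_n$ with $m(E_n)<\epsilon_n$. The function $p$ is a profile with constant $K_n$, and
$$
|p(g_{n-1}x,s)-p(x,s)|\le K_n/\ell_n.
$$
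So Proposition 3.1 applies to $g_{n-1}$ and $p$, and its diffeomorphisms satisfy $\limsup_i|\kappa_i|<\delta_n$. Let $F$ be the corresponding circle extension of $g_{n-1}$.

*(b) The averaging length.* Since $g_{n-1}$ is ergodic, (1-1) shows that the $\widetilde F$-invariant $\sigma$-algebra is generated by
$$
(x,s,t)\mapsto\big(\varphi_x(s),\ t+\log\rho_{n-1}(x)+\log p(x,s)\big).
$$
For $x\notin E_n$, this is a function of $\pi_{n-1}(x,t)$ and $s$ alone. Therefore
$$
N_{\widetilde F}(\lambda_j\times\mathrm{Leb})\le c_{n,j}:=\|(\pi_{n-1})_*\lambda_j\|+2|\lambda_j|(E_n\times\mathbb R).
$$
Using Lemma 1.1, choose $L_n$ with $\|\operatorname{av}^{\widetilde F}_{L_n}(\lambda_j\times\mathrm{Leb})\|<c_{n,j}+1/n$ for all $j\le n$.

*(c) The size of the next perturbation.* Let $\eta_n$ be given by Lemma 1.2 for $\lambda_1,\dots,\lambda_n$ and $\epsilon=1/n$. Put
$$
\delta_{n+1}:=\min\{\delta_n/2,\ \eta_n/(4L_n)\},
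$$
and choose $\ell_{n+1}\ge2$ with $CK_{n+1}^4<\delta_{n+1}\ell_{n+1}$.

*(d) The diffeomorphism.* For a large index $i$ in Proposition 3.1, put
$$
g_n:=\kappa_i\,g_{n-1},\qquad\rho_n:=p_i\,\rho_{n-1},\qquad\zeta_n:=[\tau\circ\iota_i]_n.
$$
For all large $i$ we have $|\kappa_i|<\delta_n$ and $d_0(g_n,g_{n-1})\le\gamma_{n-1}/2$. We also have $\int\rho_n\,dm>\frac12$, because this integral tends to $\int\rho_{n-1}\,dm$.

The limit distribution of $\tau\circ\iota_i$ has no atoms. So Corollary 3.2 gives (4-3) for large $i$. It also gives
$$
\|\operatorname{av}^{\widetilde g_n}_{L_n}\lambda_j\|<c_{n,j}+1/n\qquad(j\le n).\tag{4-4}
$$
From (3-3), (4-1), (4-2) and $m(E_n)<\epsilon_n$ we obtain, again for large $i$,
$$
m\Big\{\frac{\rho_n}{\rho_{n-1}}\ne\frac1{|A_n|P_n(\zeta_{n-1},\zeta_n)}\Big\}<2\epsilon_n,\tag{4-5}
$$
$$
\sum_{a_1,\dots,a_n}\big|m\{\zeta_j=a_j,\ j\le n\}-m\{\zeta_j=a_j,\ j<n\}\,P_n(a_{n-1},a_n)\big|<3\epsilon_n.\tag{4-6}
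$$
Fix an $i$ for which all these conditions hold.

*(e) The uniform tolerance.* Choose $\gamma_n\le\gamma_{n-1}/2$ so small that every $g'\in\mathrm{Diff}^1(M)$ with
$$
d_0(g',g_n)\le\gamma_n,\qquad|\omega_{g'}-\omega_{g_n}|\le2\delta_{n+1}\tag{4-7}
$$
satisfies
$$
|\log\rho_n\circ g'-\log\rho_n\circ g_n|<1/n,\qquad m\{\zeta_n\circ g'\ne\zeta_n\circ g_n\}<\epsilon_n,\tag{4-8}
$$
$$
\|\operatorname{av}^{\widetilde{g'}}_{L_n}\lambda_j-\operatorname{av}^{\widetilde g_n}_{L_n}\lambda_j\|\le1/n\qquad(j\le n).\tag{4-9}
$$
For (4-8), use the continuity of $\rho_n$, approximate the level sets of $\zeta_n$ from inside by compact sets, and note that (4-7) bounds the Jacobian of $g'$.

For (4-9), let $0\le l<L_n$ and $h:=g_n^{-l}(g')^l$. As $\gamma_n\to0$, we have $d_0(h,\mathrm{id})\to0$ uniformly in $g'$. The chain rule and the uniform continuity of $\omega_{g_n}$ give
$$
|\omega_h|\le2L_n\delta_{n+1}+o(1)\le\eta_n/2+o(1).
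$$
So for small $\gamma_n$ the choice of $\eta_n$ yields $\|\widetilde{g'}{}^{\,l}_*\lambda_j-(\widetilde g_n)^l_*\lambda_j\|=\|\widetilde h_*\lambda_j-\lambda_j\|<1/n$. This completes the induction.

Let $g:=\lim g_n\in\mathcal U$ and $\zeta:=(\zeta_n)_{n\ge1}$. By (1-3), $g'=g$ satisfies (4-7) for every $n$. By (4-5) and the Borel–Cantelli lemma, for a.e. $x$ the sequence
$$
\log\rho_n(x)-\log D_n(\zeta(x))
$$
is eventually constant. Let $\beta(x)$ be this constant.

*Claim 1.* $\zeta_*m\ll\nu$ and $\|\zeta_*m-\nu\|\le3\sum_n\epsilon_n$.

Let $\nu_n$ be the measure on $Y$ under which the first $n$ coordinates are distributed as $(\zeta_1,\dots,\zeta_n)$ and the later ones follow $P_{n+1},P_{n+2},\dots$. Then $\nu_0=\nu$. Since the chain is positive, $\nu_n\ll\nu$. By (4-6), $\|\nu_n-\nu_{n-1}\|<3\epsilon_n$. So $(\nu_n)$ converges in norm, and its limit agrees with $\zeta_*m$ on cylinders. This proves Claim 1. In particular, $\Theta_*$ maps $L^1(M\times\mathbb R)$ into $L^1(Y\times\mathbb R)$.

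*Claim 2.* If $\psi\in\mathcal I(\nu)$, then $\psi\circ\Theta\in\mathcal I(g)$.

By (4-3) and (4-8), $\sum_nm\{\zeta_n\circ g\ne\zeta_n\}<\infty$. So $\zeta(gx)$ is tail equivalent to $\zeta(x)$ for a.e. $x$. Since $g_n$ preserves $\rho_nm$, (4-7) and (4-8) give
$$
\omega_g+\log\rho_n\circ g-\log\rho_n\to0\quad\text{uniformly.}\tag{4-10}
$$
For a.e. $x$ and all large $n$, by (2-1) the left side at $x$ equals
$$
\omega_g(x)+\beta(gx)-\beta(x)-\log\Delta(\zeta(x),\zeta(gx)).
$$
This does not depend on $n$, so it is zero. Thus $\Theta\widetilde g(x,t)$ and $\Theta(x,t)$ are equivalent in the Maharam extension of the tail relation. Choosing a strictly invariant version of $\psi$ proves Claim 2.

*Claim 3.* $N_{\widetilde g}(\lambda)\le N_\nu(\Theta_*\lambda)$ for every $\lambda\in L^1(M\times\mathbb R)$.

By Lemma 1.1, (4-4) and (4-9), we have $N_{\widetilde g}(\lambda_j)\le c_{n,j}+2/n$ for all $n\ge j$. By the definition of $\beta$, the maps $\pi_n$ and $\Pi_n\circ\Theta$ agree except over a set of $x$ whose measure tends to $0$. Also $m(E_n)\to0$. Hence $\limsup_nc_{n,j}=N_\nu(\Theta_*\lambda_j)$. This proves the inequality for each $\lambda_j$. Both sides are continuous in $\lambda$, so Claim 3 follows.

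Now let $\Psi\in\mathcal I(g)$ with $|\Psi|\le1$. By Claim 3, $\Theta_*\lambda\mapsto\int\Psi\,d\lambda$ is a well defined linear functional on a subspace of $L^1(Y\times\mathbb R)$, dominated by $N_\nu$. Extend it by the Hahn–Banach theorem, keeping the domination. The extension is given by a function $\psi\in L^\infty(Y\times\mathbb R)$, and $\Psi=\psi\circ\Theta$. By Lemma 2.1, $\psi\in\mathcal I(\nu)$. $\square$

**Corollary 4.2.** *Suppose that $\zeta_*m$ charges every tail invariant set of positive $\nu$-measure, as it does whenever $\nu$ is ergodic. Then $\psi\mapsto\psi\circ\Theta$ is an isomorphism of the associated flows. In particular, if $\nu$ is ergodic then so is $g$.*

*Proof.* The map is onto and commutes with translations. Suppose that $\psi\circ\Theta=0$. The set of $y$ with $\psi(y,\cdot)\ne0$ is tail invariant and $\zeta_*m$-null. Hence it is $\nu$-null, and $\psi=0$. $\square$

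*Proof of Theorem A.* Let $\mathcal U$ be an open neighborhood of $f$ consisting of Anosov diffeomorphisms. The $C^\infty$ diffeomorphisms preserving a given smooth volume are $C^1$-dense among the $C^1$ ones [Av]. So we may assume that $f\in\mathcal V(\mathcal U)$.

If $S$ is of type $II_1$, take $g:=f$. If $S$ is of type $III$, apply Theorem 4.1 to the chain from Lemma 2.2. By Corollary 4.2, $g$ is ergodic and has the same flow as $S$. Hence it is orbit equivalent to $S$.

It remains to construct a $g$ of type $II_\infty$. Let $A_n=\{0,1\}$ and $P_n(a,1)=\epsilon_n:=2^{-3^n}$ for all $a$. Then $\nu$ is carried by one tail class, so the diffeomorphism $g$ of Theorem 4.1 is ergodic. We keep the notation of its construction and put
$$
e_n:=\prod_{j\le n}\frac1{2(1-\epsilon_j)},\qquad G_n:=\Big\{x\ \Big|\ \frac{\rho_j(x)}{e_j}=\frac{\rho_n(x)}{e_n}\text{ for all }j>n\Big\}.
$$
By (4-6), $m\{\zeta_j=1\}\le4\epsilon_j$. Together with (4-5), this gives $m(M\setminus G_n)=O(\epsilon_{n+1})$. So $\rho_\infty:=\lim\rho_n/e_n$ is positive and finite a.e. By (4-10), the measure $\rho_\infty m$ is $g$-invariant.

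Since $\rho_n\le\rho_{n-1}/\epsilon_n$, we have $\max\rho_n=O(\epsilon_{n+1}^{-1/2})$. Therefore
$$
\int\rho_\infty\,dm\ge\frac1{e_n}\int_{G_n}\rho_n\,dm\ge\frac1{e_n}\Big(\frac12-O(\epsilon_{n+1}^{1/2})\Big).
$$
As $e_n\to0$, the invariant measure is infinite. Hence $g$ is of type $II_\infty$. $\square$

*Proof of Theorem C.* Take $\mathcal U$ and $f$ as in the previous proof. Let $A_n=\{0,1\}$, let $P_1$ be uniform, and let $P_n(a,a)=1-2^{-n}$ for $n\ge2$. Then $\nu$ is carried by two tail classes, each of measure $\frac12$.

Apply Theorem 4.1 with $\sum_n\epsilon_n<\frac16$. Then $\zeta_*m$ charges both classes. By Corollary 4.2, the space of $g$-invariant functions has dimension $2$. On each of the two components, $g$ is an invertible ergodic transformation of a nonatomic space, and so it is conservative. $\square$

## 5. A generic element of the closure is of stable type $III_1$

A transformation $Q$ is *power weakly mixing* if $Q^{k_1}\times\cdots\times Q^{k_r}$ is ergodic for all $r\ge1$ and all nonzero integers $k_1,\dots,k_r$. A transformation $g$ is *of stable type $III_1$* if $\widetilde g\times R$ is ergodic for every ergodic probability preserving $R$.

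If $\widetilde g\times\widetilde g$ is ergodic, then $\widetilde g$ has no nonconstant bounded eigenfunctions. By the ergodic multiplier theorem [Aa, §2.7], $g$ is then of stable type $III_1$. So Theorem B is a special case of the following.

**Theorem 5.1.** *Let $\mathcal U$ be admissible and let $\mathcal A$ be the closure of $\mathcal V(\mathcal U)$ in $\mathcal U$. Then the set of $g\in\mathcal A$ with $\widetilde g$ power weakly mixing is a dense $G_\delta$ in $\mathcal A$.*

*Proof.* The space $\mathcal A$ is Polish. Fix $k_1,\dots,k_r$ and put $Q_g:=\widetilde g^{k_1}\times\cdots\times\widetilde g^{k_r}$. This transformation is ergodic if and only if $N_{Q_g}(\lambda)=0$ for all $\lambda$ in a countable dense subset of the measures of total mass zero in $L^1((M\times\mathbb R)^r)$. By Lemmas 1.1 and 1.2, each set
$$
\mathcal O:=\{g\in\mathcal A\mid N_{Q_g}(\lambda)<\epsilon\}
$$
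is open. By the Baire theorem, it suffices to show that every $f\in\mathcal V(\mathcal U)$ lies in the closure of $\mathcal O$.

For a positive function $\varrho$ on $M$, define $\pi_\varrho:(M\times\mathbb R)^r\to\mathbb R^r$ by
$$
\pi_\varrho\big((x_j,t_j)_j\big):=(t_j+\log\varrho(x_j))_j.
$$
If $g\in\mathcal V(\mathcal U)$ preserves $\varrho m$, then $g^{k_1}\times\cdots\times g^{k_r}$ is ergodic because $g$ is mixing. As in (1-1), it follows that $N_{Q_g}(\lambda)=\|(\pi_\varrho)_*\lambda\|$.

Let $f$ preserve $\rho m$, and put $\lambda':=(\pi_\rho)_*\lambda\in L^1(\mathbb R^r)$. Since $\lambda'$ has total mass zero, its convolution with the uniform distribution on a sufficiently large cube has norm less than $\epsilon/2$. Let $l$ be the side of such a cube.

Choose a profile $p=p(s)$, independent of $x$, such that $\log p(s)=ls+\mathrm{const}$ off a short arc around $0$. Let $\vartheta$ be the distribution of $\log p$. If the arc is short enough, then $\|\lambda'*\vartheta^{\otimes r}\|<\epsilon$.

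Apply Proposition 3.1 to $f$ and $p$. Here $\delta=0$, so $g_i\to f$ in $C^1$, and $g_i\in\mathcal V(\mathcal U)$ for large $i$. We claim that
$$
(\pi_{\rho p_i})_*\lambda\to\lambda'*\vartheta^{\otimes r}\quad\text{in norm.}\tag{5-1}
$$
We check this for arbitrary $\lambda$, not only those of total mass zero. By linearity and density, we may assume that $r=1$ and that $\lambda$ has density $u(x)u'(t)$. The left side of (5-1) is then the convolution of $u'$ with $(\log\rho p_i)_*(um)$. By (3-3) and Proposition 3.1(4), the latter measures converge weakly to $((\log\rho)_*(um))*\vartheta$. They are supported in a common compact set, so convolution with $u'\in L^1(\mathbb R)$ turns weak convergence into norm convergence. This proves (5-1).

Hence $g_i\in\mathcal O$ for all large $i$. $\square$

*Remark 5.2.* Theorems A, B and C hold, with the same proofs, with any admissible open set in place of the Anosov diffeomorphisms. By [BuWi], the $C^1$-interior of the set of accessible, center bunched, partially hyperbolic diffeomorphisms is such a set.

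## Appendix A. A divergence equation with oscillating right side

Let $\mu$ be a smooth volume on $M$ and let $V\subset M$ be open. Let $w:V\to\mathbb R$ be smooth without critical points, and put $v:=\nabla w/|\nabla w|^2$. Let $\mathcal S$ be the space of smooth functions on $M\times\mathbb T$ with compact support in $V\times\mathbb T$ and zero mean in $s$. The notation $Ia$ and $a^k$ is that of §3.

**Lemma A.1.** *Let $b\in\mathcal S$ satisfy $\int b^k\,d\mu=0$ for all $k\in\mathbb N$. Then there are smooth vector fields $X_k=k^{-1}(Ib)^kv+W_k$ on $M$ such that*
$$
\operatorname{div}_\mu X_k=b^k,\qquad\|W_k\|_{C^0}=O(k^{-2}),\qquad\|W_k\|_{C^1}=O(k^{-1}).
$$

*Proof.* For $a\in\mathcal S$ put $\mathcal La(\cdot,s):=\operatorname{div}_\mu\big(Ia(\cdot,s)\,v\big)$. Then $\mathcal La\in\mathcal S$. Since $dw(v)=1$,
$$
\operatorname{div}_\mu\big((Ia)^kv\big)=k\,a^k+(\mathcal La)^k.
$$
Applying this three times gives
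$$
b^k=\operatorname{div}_\mu\Big(\big(k^{-1}Ib-k^{-2}I\mathcal Lb+k^{-3}I\mathcal L^2b\big)^k\,v\Big)-k^{-3}(\mathcal L^3b)^k.
$$
The last term has zero $\mu$-integral, and its $C^1$-norm is $O(k^{-2})$. The operator $\operatorname{div}_\mu\nabla$ is elliptic and $M$ is closed and connected. By the Schauder estimates, there is a smooth $u_k$ with
$$
\operatorname{div}_\mu\nabla u_k=-k^{-3}(\mathcal L^3b)^k,\qquad\|u_k\|_{C^2}=O(k^{-2}).
$$
Put $W_k:=\big(-k^{-2}I\mathcal Lb+k^{-3}I\mathcal L^2b\big)^k\,v+\nabla u_k$. Each differentiation of a function $a^k$ costs a factor $O(k)$, so $W_k$ satisfies the required bounds. $\square$
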